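\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bde}{\boldsymbol\delta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Br}{Br}

\title[Character varieties with spherical boundary complex]{Which character varieties have a nonsingular compactification with spherical boundary complex?}
\author{Claude}
\date{Autonomous unpublished manuscript}

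\begin{document}

\begin{abstract}
Simpson conjectured that a generic character variety of a punctured Riemann surface has a nonsingular compactification whose boundary complex triangulates a sphere. Komyo verified two cases. We determine exactly when the statement holds for the punctured projective line, and for $GL_r$ in every genus: the multiplicities of the eigenvalues must have greatest common divisor one, or the variety must be a surface. For $SL_r$ in positive genus the answer is different, and we find it apart from two explicit families.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge0$, $n\ge1$, $r\ge2$, and let $G$ be $SL_r(\C)$ or $GL_r(\C)$. Let $\mathcal C_1,\dots,\mathcal C_n\subset G$ be semisimple conjugacy classes, where $\mathcal C_i$ has the distinct eigenvalues $\xi_{ij}$ with multiplicities $\mu^i_j$. We call $\bmu=(\mu^i_j)$ the \emph{type}. We assume that the classes are \emph{generic} \cite{HLR}: the product of all eigenvalues is $1$, and for $0<s<r$ no product formed from $s$ eigenvalues of each class is $1$. The character variety is
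\[
\cR=\Big\{(A_j,B_j;M_i)\in G^{2g}\times\prod_i\mathcal C_i\ \Big|\ \prod_{j=1}^g[A_j,B_j]\,M_1\cdots M_n=1\Big\}/\!/G .
\]
It is nonsingular and affine. Its dimension is
\begin{equation}\label{dim}
d=r^2(2g-2+n)-\sum_{i,j}(\mu^i_j)^2+2
\end{equation}
for $GL_r$, and $2g$ less for $SL_r$. For $g=0$ the two groups give the same variety. We always assume $\cR\neq\emptyset$ and $d>0$.

By a \emph{nonsingular compactification} we mean a nonsingular complete variety $X\supset\cR$ such that $D=X\setminus\cR$ is a divisor with simple normal crossings. Its \emph{boundary complex} $\Delta(D)$ has a $k$-cell for each stratum of $D$ of codimension $k+1$ in $X$.

\begin{conj}[Simpson; see {\cite[Conjecture 1.2 (2)]{Ko}}]\label{conj}
The variety $\cR$ has a nonsingular compactification for which $\Delta(D)$ is a triangulation of $S^{d-1}$.
\end{conj}

Komyo \cite{Ko} proved this for $g=0$ and the types $(1,1,1)^3$ and $(1,1)^5$. The general answer depends on the number
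\[
m=\gcd\nolimits_{i,j}\mu^i_j .
\]

\begin{thm}\label{main}
Let $g=0$, or let $G=GL_r(\C)$ and $g$ be arbitrary. Then Conjecture \ref{conj} holds for $\cR$ if and only if $m=1$ or $d=2$.
\end{thm}

\begin{thm}\label{mainSL}
Let $G=SL_r(\C)$ and $g\ge1$.
\begin{enumerate}
\item Conjecture \ref{conj} holds if $m=1$ or $r=2$.
\item It fails if $m>1$ and $r$ is not prime, except possibly when $g=1$, $r=4$ and there is just one noncentral class, of type $(2,2)$.
\end{enumerate}
\end{thm}

In all the positive cases $X$ can be chosen projective, with $K_X+D\sim0$ and with $\Delta(D)$ a simplicial PL sphere.

For example, doubling Komyo's second type gives $(2,2)^5$, a counterexample of dimension $10$ on the five-punctured line. For the twisted character varieties of a closed surface of genus $g\ge2$ (one puncture with central monodromy), the conjecture is false for every $GL_r$ but true for $SL_2$.

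\begin{rem}
Two families are left open, both for $SL_r$ in positive genus. One is the exception in Theorem \ref{mainSL} (2). The other is the case where $r$ is an odd prime and all classes are central.
\end{rem}

Most work after \cite{Ko} concerns the homotopy type of $\Delta(D)$, which does not depend on $X$. It is that of a sphere for $g=0$, $r=2$ by Simpson \cite{Si2}, and for $GL_r$ with one regular semisimple class by Su \cite{Su1}, who builds on Mellit \cite{Me}. The geometric P=W conjecture compares this homotopy type with the Hitchin base; see \cite{MMS,HS,GPW}. In another direction, log Calabi--Yau compactifications were constructed by Whang \cite{Wh} and Arg\"uz--Bousseau \cite{AB} for $SL_2$, and by Su \cite{Su2} for reductive groups. These compactifications are allowed to be singular along the boundary. Neither kind of result decides Conjecture \ref{conj}, which forces $X$ to be nonsingular and log Calabi--Yau at once (Lemma \ref{cy}).

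For the positive results we take a GIT quotient, as in \cite{Ko}, but we compactify differently. We triangulate the surface and use Lafforgue's compactification of $PGL_r^3/PGL_r$ \cite{La1,La2} for each triangle. For the negative results we use the Brauer class that obstructs a universal local system. A spherical boundary complex forces this class to be unramified, and representations over a quantum torus show that it is ramified. Both directions use a description of a dense open subset of $\cR$, valid for every type. It is a multiplicative analogue of Schofield's theorem on quiver moduli \cite{Sc}. Its proof is in the spirit of cell decompositions \cite{Me} and of abelianization \cite{GMN}.

Section 2 collects facts on logarithmic forms and the Brauer class. Section 3 constructs the open subset, and Section 4 the compactification. Section 5 proves the positive parts of the two theorems, and Section 6 the negative parts.

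\section{Preliminaries}

We write $\cR^{GL}$ or $\cR^{SL}$ when the group matters. The variety $\cR^{GL}$ is connected \cite{HLR}.

For $g=0$, it is nonempty exactly when the dimension vector attached to $\bmu$ is a root of the associated star-shaped quiver \cite{CB,HLR}. A root is imaginary exactly when $d\ge2$. Hence, for $g=0$, $m>1$ and $\bde$ indivisible,
\begin{equation}\label{root}
\text{type $m\bde$ is nonempty}\iff\text{type $\bde$ is nonempty of positive dimension.}
\end{equation}

For $g\ge1$ every type is nonempty. Take $A_1$ and the $M_i$ diagonal, $B_1$ a cyclic permutation, and the other matrices trivial. Scaling the $A_j,B_j$ gives a finite \'etale map $\cR^{SL}\times\Gm^{2g}\to\cR^{GL}$, and $\det\colon\cR^{GL}\to\Gm^{2g}$ is a fibre bundle with fibre $\cR^{SL}$. This fibre is connected, because $\det$ is surjective on $\pi_1$. Indeed, at the point just described we may multiply $B_j$ by a loop in the centralizer of $A_j$ whose determinant has winding number one, and likewise with $A_j,B_j$ exchanged.

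A regular form on a nonsingular variety is \emph{logarithmic} if it has logarithmic poles on one, and hence on every, nonsingular compactification. This property is preserved by pull-back and can be tested on a generically finite cover. A logarithmic form on a vector bundle comes from the base.

Let $\omega$ be the symplectic form of $\cR$, and put $\Omega=\omega^{d/2}$. The next proposition is essentially known (compare \cite{Me,Su2}). We include a proof.

\begin{prop}\label{log}
\begin{enumerate}
\item Over the algebraic closure of $\C(\cR)$, the form $\omega$ is a $\C$-linear combination of forms $d\log f\wedge d\log f'$. In particular $\Omega$ is logarithmic.
\item There is a normal projective compactification of $\cR$ whose boundary is a divisor, along every component of which $\Omega$ has a pole. Every logarithmic $d$-form on $\cR$ is a constant multiple of $\Omega$.
\end{enumerate}
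\end{prop}

\begin{proof}
(1) Let $K$ be this algebraic closure. Write the generic representation with $M_i=x_iC_ix_i^{-1}$ and $C_i$ constant. The formula $c(a,b)=\tr(a^{-1}da\wedge db\,b^{-1})$ defines a $2$-cocycle on $GL_\infty(K)$ with values in $\Omega^2_{K/\C}$. By the fusion formula of \cite{AMM}, $\omega$ is a constant multiple of $c(\sigma)$. Here $\sigma$ is the bar chain of the surface relation, with boundary $\sum_i[C_i]$.

Subtract from $\sigma$ the same chain for a representation defined over $\C$. This gives a cycle and does not change $c(\sigma)$. The group $H_2(GL_\infty(K),\mathbb Z)=K_2(K)\oplus\Lambda^2K^*$ is generated by the cycles $[a|b]-[b|a]$ with $a,b$ diagonal, because $K_2(K)$ is generated by symbols \cite{Mi}. On these cycles $c$ has the required form.

(2) The fundamental group is free. Let $F_k\subset\cO(\cR)$ be spanned by the products of traces of words of total length at most $k$. The algebra $R=\bigoplus F_kt^k$ is finitely generated, and the $F_k$ exhaust $\cO(\cR)$ \cite{Pr}. Goldman's formula \cite{Go}, applied on a ribbon graph with one vertex, gives $\{F_k,F_l\}\subset F_{k+l}$. So $R$ is a Poisson algebra in which $t$ is a Casimir. The same holds for its normalization $\tilde R$ \cite{Kal}.

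In characteristic zero, a derivation that kills $t$ preserves the minimal primes over $t$. Hence the Poisson bivector on $\operatorname{Proj}\tilde R$ is tangent to each component of the boundary $t=0$. Its Pfaffian vanishes there, so $\Omega$ has a pole. If $f\Omega$ is logarithmic, then $f$ has no poles on $\operatorname{Proj}\tilde R$, so it is constant.
\end{proof}

Suppose that $(X,D)$ is a nonsingular compactification with $\dv\Omega=-D$. The cone over $\Delta(D)$ is then the \emph{skeleton} of $\Omega$, that is, the space of valuations of $\C(X)$ with log discrepancy zero. It depends only on $(\C(X),\Omega)$, and so does its PL structure (\cite[Proposition 11]{dFKX}, \cite[\S3]{MMS}). For a torus with its invariant form, the skeleton is $\mathbb R^d$.

Blowing up all strata in order of increasing dimension preserves the equation $\dv\Omega=-D$. It replaces $\Delta(D)$ by its barycentric subdivision, so we can always make the complex simplicial.

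\begin{lem}\label{cy}
Let $(X,D)$ be a nonsingular compactification of $\cR$.
\begin{enumerate}
\item If some nowhere vanishing $d$-form $\nu$ on $\cR$ has a pole along every component of $D$, then $\dv\Omega=-D$.
\item If $\dv\Omega=-D$ and $\cR$ contains an open torus, then $\Delta(D)$ is a PL sphere.
\item If $\Delta(D)$ is homeomorphic to $S^{d-1}$, then every stratum contains a zero-dimensional stratum, and $\dv\Omega=-D$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the function $\Omega/\nu$ is regular on $X$, hence constant. In (2) the restriction of $\Omega$ to the torus is logarithmic, hence invariant.

In (3) every cell is a face of a top cell, and the fundamental cycle involves every top cell. By Deligne's theory the residue map
\[
H^0(X,K_X+D)=F^dH^d(\cR,\C)\longrightarrow \mathrm{Gr}^W_{2d}H^d(\cR,\C)=H_{d-1}(\Delta(D),\C)
\]
is onto. So some logarithmic $d$-form has a nonzero residue at every zero-dimensional stratum. It is a multiple of $\Omega$ by Proposition \ref{log}.
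\end{proof}

All representations parametrized by $\cR$ are irreducible. They form a principal $PGL_r$-bundle over $\cR$, which defines an Azumaya algebra $\mathcal A$ of degree $r$. Put $\beta=[\mathcal A]\in\Br(\cR)$. For $GL_r$ this is the class of the stack of local systems, viewed as a $\Gm$-gerbe over $\cR$.

For a field $K\supset\C$ and $x\in\cR(K)$, the algebra $\mathcal A_x$ contains a tautological solution of the surface relation. Conversely, a solution in a central simple $K$-algebra of degree $r$ gives a point $x$ for which $\mathcal A_x$ is that algebra. For $SL_r$ the determinant is read as the reduced norm.

\section{An open subset of the character variety}

For a primitive $m$-th root of unity $\zeta$, let $\cN_h(m,\zeta)$ be the $GL_m$-character variety of genus $h$ with one puncture and local monodromy $\zeta$. For $m=1$ it is $\Gm^{2h}$.

Write $\bmu=m\bde$ and $\zeta=\prod\xi_{ij}^{\delta^i_j}$. By genericity $\zeta$ is a primitive $m$-th root of unity.

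\begin{thm}\label{open}
Define $h\ge1$ by $\dim\cR^{GL}=m^2(2h-2)+2$. There is an open immersion $\cN_h(m,\zeta)\to\cR^{GL}$ that preserves the Brauer class $\beta$.
\end{thm}

We lower the rank step by step, within the following class of moduli problems.

\begin{dfn}
A \emph{pattern} $\cS$ consists of a finite set of \emph{colours} $i$, numbers $\kappa_i\in\C^*$, and finitely many oriented polygons (monogons and bigons are allowed), with the following data.
\begin{enumerate}
\item Each corner $c$ has a set $J_c$ of colours.
\item A side from $c$ to $c'$ is \emph{full} or \emph{split}. A full side has one \emph{block} $(J_c,J_{c'})$. A split side has two blocks $(J^1,J'^1)$ and $(J^2,J'^2)$, where $J_c=J^1\sqcup J^2$ and $J_{c'}=J'^1\sqcup J'^2$. The two sets of a block are nonempty and have equal size. So $|J_c|$ depends only on the polygon, and we call it the \emph{rank}.
\item The blocks are matched in pairs, a block $(J,J')$ with a block $(J',J)$.
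\item For $i\in J_c$, take the block starting at $c$ whose first set contains $i$. Let $c^+$ be the corner where the matched block ends. We require that the corners containing $i$ form one cycle under $c\mapsto c^+$.
\end{enumerate}
\end{dfn}

\begin{dfn}
A \emph{linear datum} consists of a vector space $V_P$ for each polygon $P$, a subspace $A_s\subset V_P$ for each split side $s$ of $P$, and an isomorphism between the spaces of any two matched blocks. The space of a block is $V_P$ for a full side. It is $A_s$ or $V_P/A_s$ for the first or second block of a split side.

A \emph{solution of level $m$} is a linear datum together with a decomposition $V_P=\bigoplus_{i\in J_c}W_{c,i}$ into $m$-dimensional subspaces at every corner. We require that
\[
A_s=\bigoplus_{i\in J^1}W_{c,i}=\bigoplus_{i\in J'^1}W_{c',i},
\]
that the isomorphisms carry (the image of) $W_{c,i}$ to (that of) $W_{c^+,i}$, and that their composite around the cycle of $i$ is $\kappa_i$. Let $\cX_m(\cS)$ be the stack of solutions.
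\end{dfn}

Suppose that all sides are full. Then the polygons glue to a closed oriented surface, and a solution is a local system on the complement of the vertices. At each vertex it is decomposed into summands of rank $m$, with local monodromies $\kappa_i$. We call $\cS$ \emph{terminal} if, in addition, $\kappa$ is constant at each vertex.

\begin{dfn}
A pattern $\cS'$ is a \emph{reduction} of $\cS$ if the following conditions hold. It has the colours of $\cS$, with the same $\kappa_i$, and possibly new colours with $\kappa_i=\pm1$. Two colours share a corner of $\cS'$ only if both are new or they share a corner of $\cS$. Finally, for every $m$ we are given a tower of vector bundles $\mathcal U_m\to\cX_m(\cS')$ and a morphism $\Phi_m\colon\mathcal U_m\to\cX_m(\cS)$ such that:
\begin{enumerate}
\item[(a)] scalar automorphisms act trivially on the bundles, and $\Phi_m$ is injective on automorphism groups and is the identity on scalars;
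\item[(b)] if $\Phi_m(u)$ and $\Phi_m(u')$ have isomorphic linear data, then so do the images of $u$ and $u'$ in $\cX_m(\cS')$.
\end{enumerate}
\end{dfn}

Reductions can be composed, by pulling back the bundles.

\begin{lem}\label{reduce}
Every pattern $\cS$ has finitely many terminal reductions whose maps $\Phi_1$ are jointly surjective. They remain reductions if the $\kappa_i$ of $\cS$ are changed, provided that the same equalities hold among colours sharing a corner.
\end{lem}

\begin{proof}
Call a polygon \emph{finished} if it lies in a closed surface glued from polygons with only full sides, with $\kappa$ constant at each vertex. Consider the unfinished polygons of largest rank. Their full sides are matched with each other. Glue along these sides, and let $B$ be a connected component of the result. It is a compact oriented surface whose boundary consists of split sides. A solution gives a local system $V$ on $B$ minus its interior vertices.

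We use two moves. The move in Step 1 lowers the number of interior vertices of $B$. The move in Steps 2 and 3 replaces $B$ by polygons of smaller rank. So the process stops. The moves use only the equalities mentioned in the statement.

\textbf{Step 1.} Suppose that $\kappa$ is not constant on the set $J$ of colours at an interior vertex. Let $J^1$ be a level set of $\kappa$, and put $J^2=J\setminus J^1$. At one corner of this vertex, insert a split side with blocks $(J^1,J^1)$ and $(J^2,J^2)$. Match these with the sides of two new monogons.

In a solution of the new pattern, the monodromy around the old vertex preserves a subspace $A$. It acts on the summands of $A$ and $V/A$ by the $\kappa_i$. The two spectra are disjoint, so $A$ has a unique invariant complement. Lifting the decomposition of $V/A$ to this complement gives a solution of the old pattern. This defines a surjective map $\Phi_m$ with no added bundle. Property (a) is clear, and (b) holds because $A$ is an eigenspace of the monodromy.

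\textbf{Step 2.} Suppose that $\kappa$ is constant at each interior vertex. Then $\partial B\neq\emptyset$, as $B$ is unfinished. Choose a spine in the interior of $B$ with all valences at most $3$, having the interior vertices of $B$ among its univalent vertices. Join the boundary vertices across the collar to distinct interior points of its edges. This gives a graph $\Gamma$. Cutting $B$ along $\Gamma$ gives one polygon $F_s$ for each split side $s$, and $A_s$ extends over $F_s$ by parallel transport.

Take a solution of level one. At a new vertex of $\Gamma$ we see at most three subspaces of $V$. Such a configuration is a direct sum of indecomposable ones. Each indecomposable is either one-dimensional or a plane with three distinct lines. Choose a decomposition, and introduce one new colour for each summand. Put $\kappa=1$ for a one-dimensional summand and $\kappa=-1$ for a plane.

At an interior vertex of $B$ we see one subspace $A_s$. Choose $J=J^1\sqcup J^2$ such that $A_s$ is the graph of a map $u\colon\bigoplus_{J^1}W_i\to\bigoplus_{J^2}W_i$, and apply $1+u$ to the decomposition. At a boundary vertex both adjacent subspaces are already sums of the $W_i$. So at every corner of $F_s$, each of $A_s$ and $V/A_s$ is now a sum of lines of distinct colours.

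Define $\cS'$ by replacing the polygons of $B$ with two copies of every $F_s$, which carry $A_s$ and $V/A_s$. The two copies of $s$ are full sides, and they take over the matchings of the two blocks of $s$. Along an edge of $\Gamma$ we see two subspaces $A$ and $A'$. Each induces a subspace of the other and of the quotient by the other, and these give the remaining sides. The nonzero spaces among
\begin{equation}\label{four}
A\cap A',\qquad A/(A\cap A'),\qquad A'/(A\cap A'),\qquad V/(A+A')
\end{equation}
occur as blocks once on each side of the edge, and we match them.

Every colour forms one cycle with the stated $\kappa_i$. This is immediate except for a plane. There the lines $A_j$ are spanned by vectors with $v_1+v_2+v_3=0$, and the cycle
\[
A_1\to V/A_2\to A_3\to V/A_1\to A_2\to V/A_3\to A_1
\]
sends $v_1$ to $-v_1$. We have obtained a solution of $\cS'$. Only finitely many patterns $\cS'$ arise in this way.

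\textbf{Step 3.} Conversely, take a solution of $\cS'$ of level $m$. At a vertex $x$ of $\Gamma$ put $V_x=\bigoplus_iW_i\otimes N_i$. Here $W_i$ is the summand of colour $i$ at one adjacent corner, and $N_i$ is the indecomposable that gave rise to $i$ (a line, if $i$ is old). The space $V_x$ has a subspace for each adjacent face. The matchings identify these subspaces and their quotients with the spaces of the corresponding polygons. Around a new vertex the identifications close up, by the choice of $\kappa_i$. Around an interior vertex of $B$ they close up to the prescribed scalar.

For an edge from $x$ to $y$, we now have isomorphisms between the spaces $A$, $V/A$, $A'$, $V/A'$ at the two ends, and they agree on the spaces \eqref{four}. The decompositions split $V_x$ and $V_y$ into these four pieces. An isomorphism $V_x\to V_y$ inducing the given ones therefore exists. All its blocks are determined except the block $V/(A+A')\to A\cap A'$, which is arbitrary.

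These free blocks, together with the maps $u$ at the interior vertices, form a vector bundle $\mathcal U_m$ over $\cX_m(\cS')$. A point of $\mathcal U_m$ gives a local system on $\Gamma$. This extends to $B$ minus its interior vertices, with the prescribed scalar monodromies. It has the subspaces $A_s$, and it has a decomposition at each old vertex (apply $(1+u)^{-1}$ at the interior ones). This defines $\Phi_m$.

The linear datum of $\cS'$ is recovered from that of $\cS$ by the construction of Step 2, so (a) and (b) hold. The solution with which Step 2 began lies in the image of $\Phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Cut the closed surface of genus $g$ into polygons whose vertices are the punctures. Make all sides full, and put $\delta^i_j$ colours with $\kappa=\xi_{ij}$ at the $i$-th vertex. The linear data of the solutions of level $m$ are the local systems parametrized by $\cR^{GL}$.

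Choose generic eigenvalues $\xi^0$ of type $\bde$ \cite{HLR}, and let $\cR^0$ be their $GL_{r/m}$-character variety. It is nonempty by Section 2, and has dimension $2h$ by \eqref{dim}. Apply Lemma \ref{reduce} with $\xi^0$ in place of $\xi$. We obtain a terminal reduction $\cS'$ for which $\mathcal U_1\to\cR^0$ is dominant. Let $\Sigma$ be its closed surface.

Each component of $\Sigma$ contributes a factor $\Gm$ to the automorphism group of a point of the zero section. The local systems in $\cR^0$ have only scalar automorphisms, so $\Sigma$ is connected by (a). The vertices of $\Sigma$ divide the $\delta^i_j$ colours belonging to $\xi_{ij}$ into sets whose size is the rank of $\Sigma$. Since $\bde$ is indivisible, this rank is one. The product of all the $\kappa_i$ is $\pm\prod(\xi^0_{ij})^{\delta^i_j}=\pm1$. The sign is $+$, because a solution of level one exists.

Let $h'$ be the genus of $\Sigma$. The zero section gives a map $\Gm^{2h'}\to\cR^0$, which is injective by (b). The form $\Omega$ of $\cR^0$ pulls back to a nonzero logarithmic form on $\mathcal U_1$. This form comes from the base, so it is nonzero on the zero section. Hence the map is also dominant, and $h'=h$.

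Now return to $\xi$ and to level $m$. The product of the $\kappa_i$ is $\zeta$, so $\cX_m(\cS')$ is the stack of local systems of $\cN_h(m,\zeta)$. The zero section gives a morphism $\cN_h(m,\zeta)\to\cR^{GL}$. It is injective by (b), and it preserves $\beta$ by (a). Both varieties are nonsingular and irreducible of the same dimension, so it is an open immersion.
\end{proof}

\section{A compactification of the character variety}

In this section $V=\C^r$, $G=GL(V)$ and $\mathfrak g=\operatorname{End}V$. Put $G'=PGL_r\times\Gm$, with the isogeny $a\mapsto([a],\det a)$ from $G$. Let $\overline G\supset G'$ be the product of the wonderful compactification of $PGL_r$ and $\mathbb P^1$. Put $\mathcal E=\dv\nu_{G'}+\partial\overline G$, where $\nu_{G'}$ is an invariant volume form.

The action of $\mathfrak g\oplus\mathfrak g$ generates the logarithmic tangent bundle of $\overline G$ \cite{Br}. The kernel $\mathfrak l$ is a subbundle, with fibre $\{(x,axa^{-1})\}$ over the image of $a\in G$. By continuity, $\mathfrak l$ is its own orthogonal for the form $\tr(x'y')-\tr(xy)$. Thus
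\begin{equation}\label{cot}
\Omega^1_{\overline G}(\log)\cong\mathfrak l .
\end{equation}

Let $T=G\backslash G^3$ be the variety of triples $u=(u_0,u_1,u_2)$ modulo left multiplication. It parametrizes local systems on a triangle that are framed at the corners, with transport $u_b^{-1}u_a$ along the sides. The group $G^3$ acts on the right, with one factor for each corner. Let $\nu_T$ be an invariant volume form.

Put $S=\{i\in\mathbb N^3\mid i_0+i_1+i_2=r\}$. For $i\in S$ define
\[
\Delta_i(u)\in E_i=(\Lambda^{i_0}V\otimes\Lambda^{i_1}V\otimes\Lambda^{i_2}V)^*,\qquad \Delta_i(u)(v^0,v^1,v^2)=\det(u_0v^0,u_1v^1,u_2v^2).
\]
This embeds $T$ in $\mathbb E=\Gm\backslash\prod_i(E_i\setminus0)$. The torus $\mathbb T=\Gm^S/\Gm$ acts freely on $\mathbb E$. It contains the torus $\mathbb T_0=\Gm^3/\Gm$ that rescales the $u_a$.

\begin{thm}[{Lafforgue \cite{La1}, \cite[Chapters 2 and 3]{La2}}]\label{laf}
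There are a normal toric variety $\mathsf A$ with torus $\mathbb T/\mathbb T_0$ and a $\mathbb T\times G^3$-invariant closed subscheme $\mathcal L\subset\mathsf A\times\mathbb E$ with the following properties. The map $\mathcal L\to\mathsf A$ is smooth, its fibre over $1$ is $T$, and $\mathcal L/\mathbb T$ is projective.
\end{thm}

The smoothness statement is special to at most three factors, which is the only case we use.

Let $K=\C((t))$ and $\cO=\C[[t]]$. A point $u\in T(K)$ gives three lattices $L_a=u_a\cO^r$. Say that a family of $r$ vectors has \emph{type} $i$ if it consists of $i_a$ vectors from $L_a$ for $a=0,1,2$. Let $\eta(i)$ be the maximum of $\log|\det|$ over such families. The function $\eta$ is a hive (\cite{Kam}; see also \cite{La2}). That is, for $\{a,b,c\}=\{0,1,2\}$ and $x\in\mathbb N^3$ with sum $r-2$,
\begin{equation}\label{hive}
\eta(x+e_a+e_b)+\eta(x+e_a+e_c)\ge\eta(x+2e_a)+\eta(x+e_b+e_c).
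\end{equation}

\begin{prop}\label{triangle}
There is a $G^3$-equivariant projective nonsingular compactification $\overline T$ of $T$ with the following properties. The transport along each side extends to a morphism $f_k\colon\overline T\to\overline G$ $(k=1,2,3)$, and its graph extends to a morphism to $\mathrm{Gr}(r,V\oplus V)$. Moreover
\begin{equation}\label{half}
2(\dv\nu_T+\partial\overline T)\le f_1^*\mathcal E+f_2^*\mathcal E+f_3^*\mathcal E .
\end{equation}
\end{prop}

\begin{proof}
The ratios of the $\det u_a$ give a finite \'etale map $T\to(T/\mathbb T_0)\times\Gm^2$. The normalization of $(\mathcal L/\mathbb T)\times\mathbb P^2$ in $T$ is toroidal, by Theorem \ref{laf} and Abhyankar's lemma. The $\Delta_i$ with some $i_a=0$ are the exterior powers of the transports. They give the maps to the wonderful compactification, and they show that the minors of each size generate the ideal of a Cartier divisor supported on the boundary. So a sufficiently fine projective toroidal resolution $\overline T$ carries all the required morphisms.

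We prove \eqref{half} by testing it on an arbitrary point $u\in T(K)$.

\textbf{Step 1.} Put $\Lambda_a=\operatorname{End}L_a$. These lattices in $\mathfrak g_K$ are self-dual for the trace form. For a lattice $\Lambda\subset\mathfrak g_K$, let $\ell(\Lambda)$ be its relative length over any $\Lambda_a$, which is positive for larger lattices. Define $\ell$ on lattices in $\mathfrak g_K^2$ in the same way.

The logarithmic tangent lattice of $\overline G$ for the side $ab$ is $\Lambda_a+\Lambda_b$. So the order of $\mathcal E$ along this side is $\ell(\Lambda_a\cap\Lambda_b)$.

The cotangent space of $T$ at $u$ is $\{(x_0,x_1,x_2)\in\mathfrak g_K^3\mid\sum x_a=0\}$. We identify it with $\mathfrak g_K^2$ by any two coordinates. By properness, a $\mathbb T(K)$-translate of $u$ is an $\cO$-point of $\mathcal L$. The fibre of $\Omega^1_{\mathcal L/\mathsf A}$ at this point is a lattice $F$ in the cotangent space. Since $\mathcal L\to\mathsf A$ is smooth and equivariant, $F$ is an extension of $(\operatorname{Lie}\mathbb T_0)^*\otimes\cO$ by the logarithmic cotangent lattice of $\mathcal L/\mathbb T$. So it has the same determinant as the logarithmic cotangent lattice of $\overline T$. We must therefore show
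\begin{equation}\label{length}
2\ell(F)\le\ell(\Lambda_0\cap\Lambda_1)+\ell(\Lambda_0\cap\Lambda_2)+\ell(\Lambda_1\cap\Lambda_2).
\end{equation}

Call a basis $v$ of type $i$ \emph{optimal} if $\log|\det v|=\eta(i)$. Let $P=(P_0,P_1,P_2)$ be the projectors onto the spans of its three parts. Then $d\log\det v=P$, and $P_a\in\Lambda_a$ by Cramer's rule. On each $E_i$ we can choose linear coordinates that are given by decomposable tensors and are units at our $\cO$-point. Each of them is the determinant of an optimal basis. The logarithmic differentials of their ratios generate $\Omega^1_{\mathbb E}$ at this point. Hence $F$ is spanned by differences $P-P'$ of such triples.

\textbf{Step 2.} We claim that $\tr(P_aP'_c)\in\cO$ for all $a,c$ and all optimal bases $v,v'$. Modulo $\cO$, the $3\times3$ matrix of these traces has zero diagonal, and its row and column sums are zero. So its off-diagonal entries agree up to sign, and it suffices to treat one pair $a\neq c$.

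Let $i,j$ be the types of $v,v'$. Choose $a\ne c$ with $i_a\le j_a$ and $i_c\ge j_c$. We may assume $i_a,j_c>0$, since otherwise the trace is zero. Put $\phi(y)=\eta(y+e_c)-\eta(y+e_a)$. By \eqref{hive},
\[
\phi(x+e_a)\ge\phi(x+e_b)\ge\phi(x+e_c).
\]
We pass from $j-e_c$ to $i-e_a$ by moving units from $a$ to $b$ and then from $b$ to $c$. Hence $\phi(i-e_a)\le\phi(j-e_c)$.

In terms of dual bases, $\tr(P_aP'_c)=\sum v_k^*(v'_l)\,v_l'^*(v_k)$, where $v_k$ runs through part $a$ of $v$ and $v'_l$ through part $c$ of $v'$. By Cramer's rule,
\[
\log|v_k^*(v_l')|\le\phi(i-e_a),\qquad \log|v_l'^*(v_k)|\le-\phi(j-e_c).
\]
So every term lies in $\cO$.

\textbf{Step 3.} Let $F_a\subset\Lambda_a$ be the $a$-th projection of $F$. By Step 2 the trace form is integral on $F_0+F_1$, so $\ell(F_0+F_1)\le0$. Therefore
\[
\ell(F_0)+\ell(F_1)\le\ell(F_0\cap F_1)\le\ell(\Lambda_0\cap\Lambda_1).
\]
The kernel of $F\to F_0$ is contained in $\Lambda_1\cap\Lambda_2$, so $\ell(F)\le\ell(F_0)+\ell(\Lambda_1\cap\Lambda_2)$. Similarly $\ell(F)\le\ell(F_1)+\ell(\Lambda_0\cap\Lambda_2)$. The three inequalities add up to \eqref{length}.
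\end{proof}

Replace each puncture by a boundary circle with one vertex, and triangulate the resulting surface using only these vertices. Let $N$ be the number of triangles. Orient the edges, with the surface to the left of each boundary edge. Fix $C_i\in\mathcal C_i$.

Let $Z\subset T^N$ be the locus where the two transports along each interior edge agree, and the transport along the $i$-th boundary edge is $C_i$. Let $H$ be the product of the centralizers of the $C_i$, modulo the diagonal scalars. Then $Z\to\cR^{GL}$ is a principal $H$-bundle.

Each edge $e$ gives a map $f_e\colon\overline T^N\to\overline G$ from the triangle on its left. An interior edge also gives a map $f'_e$ from the triangle on its right. Blow up strata of $\overline T^N$ until the following holds for every interior $e$ and every boundary component of $\overline G$: locally, the equation of one of its pull-backs by $f_e$ and $f'_e$ divides the other. Call the result $Y$. The group $G^{3N}$ still acts on it. Let $\overline Z$ be the closure of $Z$ in $Y$.

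The graphs $R_e$ of the transports give an $H$-equivariant morphism
\[
\overline Z\longrightarrow\mathbb G=\prod_{e\text{ interior}}\mathrm{Gr}(r,V_{s(e)}\oplus V_{t(e)}),
\]
where $V_i$ is the copy of $V$ at the $i$-th vertex, and $s(e),t(e)$ are the ends of $e$.

Choose integers $\theta_{ij}$ with $\sum\theta_{ij}\mu^i_j=0$, and an integer $w>\sum|\theta_{ij}|\mu^i_j$. Number the interior edges, and put $w_e=3^ew$. Let $V'=(V'_i\subset V_i)$ be a family of $C_i$-invariant subspaces, with eigenspaces $V'_{ij}$. Put
\begin{align*}
\epsilon_e(V')&=\dim V'_{s(e)}+\dim V'_{t(e)}-2\dim\big(R_e\cap(V'_{s(e)}\oplus V'_{t(e)})\big),\\
\lambda(V')&=\sum_ew_e\epsilon_e(V')+\sum_{i,j}\theta_{ij}\dim V'_{ij}.
\end{align*}
Polarize $\mathbb G$ by $\bigotimes_e\big((\det R_e)^{-2}\otimes\det V_{s(e)}\otimes\det V_{t(e)}\big)^{w_e}$, twisted by the character corresponding to $\theta$. By the Hilbert--Mumford criterion, as in \cite{Ki}, a point is semistable (resp.\ stable) exactly when $\lambda(V')\ge0$ (resp.\ $>0$) for all proper nonzero $V'$.

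The stabilizer of a point is the unit group of an algebra, modulo scalars, so it is connected. Hence $H$ acts freely on the stable locus. We call a point of $\overline Z$ (semi)stable if its image in $\mathbb G$ is, and we put $X=\overline Z^{\,s}/H$.

\begin{prop}\label{quot}
The variety $X$ is nonsingular and quasi-projective. It contains $\cR^{GL}$ as the complement of a divisor $D$ with simple normal crossings. Some nowhere vanishing form of top degree on $\cR^{GL}$ has a pole along every component of $D$.

Let $Z_1\subset Z$ be closed and $H$-invariant, and suppose that every semistable point of its closure is stable. Then the closure of $Z_1/H$ in $X$ is projective.
\end{prop}

\begin{proof}
At a point of $Z$ all $\epsilon_e(V')$ are nonnegative, and they all vanish only if $V'$ is a local subsystem. By irreducibility and the choice of $w$, every point of $Z$ is stable. By descent along the principal bundle $\mathbb G^s\to\mathbb G^s/H$, the quotient $X$ exists and is projective over $\mathbb G^s/H$. This also gives the last assertion.

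\textbf{Step 1.} Weaken the equations of $Z$ by imposing them only in $G'$, and on the first boundary edge only in $PGL_r$. The original equations then hold up to $r$-th roots of unity. For the first boundary edge this follows by multiplying determinants. So $Z$ is open and closed in the solution set of the weakened equations.

Let $z\in\overline Z^{\,s}$. Choose local coordinates $y_k,t_l$ on $\overline G$ at $f_e(z)$ such that the $t_l$ define the boundary. For an interior edge the equations are
\[
f_e^*y_k-f_e'^*y_k=0,\qquad f_e^*t_l/f_e'^*t_l-1=0 .
\]
The ratio is a unit near $z$, because it or its inverse is regular, and it equals $1$ on $Z$. The differentials of these equations at $z$ are the $f_e^*\alpha-f_e'^*\alpha$, where $\alpha$ runs through a basis of logarithmic covectors. For a boundary edge they are the $f_e^*\alpha$, where on the first one $\alpha$ comes from $PGL_r$.

\textbf{Step 2.} We claim that these differentials are linearly independent in $\Omega^1_Y(\log)|_z$. By \eqref{cot}, a relation assigns to each edge an element $(x_e,x'_e)\in\mathfrak l$, that is, a matrix at each end of the edge. Evaluate the relation on the vector fields of the factor $G$ at one corner of one triangle. We find that the matrices on the two edge ends at this corner agree.

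So there is a single matrix $x_i$ at the $i$-th vertex. The boundary edge shows that $x_i$ commutes with $C_i$. By continuity, $f_e^*\mathfrak l$ preserves $R_e$ at every point of $Y$. Thus $(x_i)$ lies in the Lie algebra of the stabilizer of $(R_e)$, and by stability it is a scalar. On the first boundary edge it is traceless, so it is zero. This proves the claim.

The equations are regular functions, so their differentials have no residues. They are therefore independent on the stratum through $z$. Hence their zero set is nonsingular at $z$ and transversal to the boundary, and it coincides with $\overline Z$ near $z$. These properties pass to the free quotient $X$.

\textbf{Step 3.} Divide the product of the forms $\nu_T$ by the invariant volume forms of the equations. This gives an $H$-invariant nowhere vanishing form $\nu_Z$ on $Z$. By Step 2, an interior edge contributes $f_e^*\Omega^1_{\overline G}(\log)$ to the conormal bundle of $\overline Z^{\,s}$, and a boundary edge contributes a trivial bundle. So on $\overline Z^{\,s}$ we have
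\[
\dv\nu_Z+\partial\overline Z^{\,s}=\sum_{\text{triangles}}(\dv\nu_T+\partial\overline T)-\sum_{e\text{ interior}}f_e^*\mathcal E\le0 .
\]
The inequality follows from \eqref{half}, because each interior edge occurs twice as a side, and $f_e^*\mathcal E=0$ on $\overline Z$ for a boundary edge. Contracting $\nu_Z$ with a basis of $\operatorname{Lie}H$ gives the required form on the quotient.
\end{proof}

\section{$m=1$, $d=2$, and $r=2$}

\begin{thm}\label{pos}
Suppose that $m=1$, or $d=2$, or $G=SL_2(\C)$. Then $\cR$ has a projective nonsingular compactification with $\dv\Omega=-D$ whose boundary complex is a simplicial PL sphere of dimension $d-1$.
\end{thm}

\begin{proof}
\textbf{Step 1: $m=1$.} The vector $\bmu$ is primitive. So we can choose $\theta$ to be nonzero on every integer vector between $0$ and $\bmu$ other than these two. For proper nonzero $V'$ we then have $\lambda(V')\not\equiv0\pmod w$. Thus every semistable point is stable, and $X$ is projective. By Theorem \ref{open}, $\cR^{GL}$ contains an open torus. Proposition \ref{quot} and Lemma \ref{cy} give the result for $GL_r$.

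For $SL_r$, blow up strata of $X$ until $\det$ extends to a morphism to $(\mathbb P^1)^{2g}$. A general fibre is nonsingular and transversal to the strata, and its interior is isomorphic to $\cR^{SL}$. Divide the form of Proposition \ref{quot} by the invariant form of $\Gm^{2g}$. This gives a form on the fibre to which Lemma \ref{cy} (1) applies. The restriction of $\det$ to the open torus is a translate of a homomorphism. Since the fibre is irreducible, it contains an open torus, and Lemma \ref{cy} (2) applies.

\textbf{Step 2: $d=2$ and $m>1$.} By the dimension formula this does not occur for $SL_r$ with $g\ge1$. So $\cR=\cR^{GL}$ and $h=1$. The variety $\cN_1(m,\zeta)$ is a two-dimensional torus, with coordinates the scalars $A_1^m$ and $B_1^m$.

Take the minimal resolution of the surface in Proposition \ref{log} (2). All exceptional curves lie over the boundary. By minimality, $-\dv\Omega$ is effective and contains all of them. Since $\Omega$ is logarithmic, this divisor is reduced and log canonical, hence nodal. Blow up the nodes and apply Lemma \ref{cy} (2).

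\textbf{Step 3: stability for $G=SL_2$ and $m=2$.} All classes are central, so we may assume $n=1$, $C_1=-1$ and $g\ge2$. Take $\theta=0$. Let $Z_1\subset Z$ be the preimage of a fibre of $\det$. We claim that every semistable point of its closure is stable.

Suppose not. Then there are a $K$-point of $Z_1$ and a line $V'\subset V$ with $\lambda(V')=0$ at the limit point. Each $\epsilon_e(V')$ is $0$ or $\pm2$, so all of them vanish by the choice of the $w_e$. Take $V'$ to be the first coordinate line.

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)$ be the transport along an edge, and let $\|\gamma\|$ be the largest absolute value of an entry. Up to sign, the Pl\"ucker coordinates of its graph are $1,a,b,c,a',\det\gamma$, and $\det\gamma$ is constant. So $\epsilon_e(V')=0$ means that
\[
|c|<\|\gamma\|=\max(|a|,|a'|).
\]
Conjugate all transports by $\diag(t^\varepsilon,1)$ for a small rational $\varepsilon>0$. Then also $|b|<\|\gamma\|$.

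We work in the multiplicative group of the field, modulo the elements $1+x$ with $|x|<1$. Put
\[
\chi(\gamma)=a\ \text{ if }|a|=\|\gamma\|,\qquad \chi(\gamma)=(\det\gamma)/a'\ \text{ if }|a'|=\|\gamma\| .
\]
The two definitions agree when both apply, and $\chi(\gamma^{-1})=\chi(\gamma)^{-1}$. If $\gamma_1$ and $\gamma_2$ fall under the same case, then so does $\gamma_1\gamma_2$, and $\chi(\gamma_1\gamma_2)=\chi(\gamma_1)\chi(\gamma_2)$. Among the three sides of a triangle, two fall under the same case. So the product of $\chi$ around every triangle is $1$. Multiplying over all triangles gives $\chi(C_1)=1$, whereas $\chi(C_1)=-1$. This proves the claim.

Hence the closure in $X$ of each fibre of $\det$ is projective. As in Step 1, a general fibre gives a nonsingular compactification of $\cR^{SL}$ with $\dv\Omega=-D$.

\textbf{Step 4: the boundary complex in Step 3.} We use Fenchel--Nielsen coordinates. Choose a pants decomposition of the closed surface, with $k=3g-3$ curves. Adjoin to $\C(\cR)$ an eigenvalue $t_j$ for each curve. For general $t$, each pair of pants carries a unique local system with these eigenvalues. It is irreducible, and it is defined over $\C(t)$ together with its eigenvectors. Gluing identifies the extension field with the function field of a torus $\Gm^k\times T'$. Here $T'$ is the torus of twists $\tau$ along the curves, modulo a finite group of signs.

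The $\log t_j$ are commuting Hamiltonians for the twists \cite{Go}, so $\Omega$ pulls back to an invariant form. The extension is Galois with group $\{\pm1\}^k$. An element $s$ acts by $(t,\tau)\mapsto(t^s,f_s(t)\,\tau^s)$ with $f_s$ rational. So it acts on the skeleton $\mathbb R^k\times\mathbb R^k$ by
\[
(x,y)\longmapsto(sx,\ sy+\varphi_s(x)),
\]
where $\varphi_s$ is PL and homogeneous. Averaging the zero section over the group gives an equivariant PL section. Subtracting it from $y$ removes the $\varphi_s$.

Under a finite extension, a valuation has log discrepancy zero exactly when its restriction does. So the skeleton of $\cR$ is the quotient $(\mathbb R^2/\pm1)^k$. The quotient map is PL, because the valuation of a rational function is a PL function on a skeleton. The cone $(\mathbb R^2/\pm1)^k$ is PL isomorphic to $\mathbb R^{2k}$, so $\Delta(D)$ is a PL sphere.
\end{proof}

\section{$m>1$}

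Throughout this section $m>1$ and $\dim\cR^{GL}>2$, so that $h\ge2$. Put $\cN=\cN_h(m,\zeta)$, and let $\Omega_\cN$ be its volume form.

\begin{lem}\label{corner}
Let $x_1,\dots,x_e$ be local coordinates on a nonsingular variety with a dominant, generically finite rational map to $\cN$. Suppose that $\Omega_\cN$ pulls back to a unit times $d\log x_1\wedge\dots\wedge d\log x_e$. Then $\beta$ is trivial over $\mathbb K=\C((x_1))\cdots((x_e))$.
\end{lem}

\begin{proof}
The algebraic closure of $\mathbb K$ is obtained by adjoining roots of the $x_i$. Let $v$ be its valuation, with values in $\mathbb Q^e$. The derivations $\partial_i=x_i\partial/\partial x_i$ act termwise. So $\partial_if/f$ lies in the valuation ring, and its residue is the $i$-th coordinate of $v(f)$.

By Proposition \ref{log} (1), the matrix $\omega(\partial_i,\partial_j)$ has entries in the valuation ring. Its Pfaffian is a unit by hypothesis, so its inverse also has entries in that ring. Therefore
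\begin{equation}\label{small}
v(f)=0\ \Longrightarrow\ v\big(\{f,f'\}/(ff')\big)>0\quad\text{for all }f'\neq0 .
\end{equation}

Since $h\ge2$ and every element of $SL_m(\C)$ is a commutator, the pair $(A_1,B_1)$ takes arbitrary values on $\cN$. So at the generic point $A_1$ has distinct eigenvalues $t_1,\dots,t_m$, and the diagonal entries $b_i$ of $B_1$ in an eigenbasis are nonzero. Goldman's formula \cite{Go} gives
\[
\{\tr A_1^k,\tr A_1^l\}=0,\qquad\{\tr A_1^k,\tr A_1^lB_1\}=c\,k\,\tr A_1^{k+l}B_1
\]
for a constant $c\neq0$. Equivalently, $\{t_i,t_j\}=0$ and $\{t_i,b_j\}=c\,\delta_{ij}t_ib_j$.

For $i\ne j$, take $f=t_i/t_j$ and $f'=b_i$. Then $\{f,f'\}/(ff')=c$, so $v(t_i)\neq v(t_j)$ by \eqref{small}. The Galois group preserves $v$, so all $t_i$ lie in $\mathbb K$. An algebra of degree $m$ that contains an element with $m$ distinct rational eigenvalues is split.
\end{proof}

For residues and purity of Brauer groups we refer to \cite{CS}.

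\begin{prop}\label{obs}
If Conjecture \ref{conj} holds for $\cR$, then $\beta$ vanishes at every point of $\cR$ over a rational function field in two variables.
\end{prop}

\begin{proof}
For $GL_r$, put $U=\cR$, and let $(X,D)$ be the given compactification. For $SL_r$, put $U=\cR\times\Gm^{2g}$, and take the product of the given compactification with $(\mathbb P^1)^{2g}$. By Lemma \ref{cy} (3), $K_X+D\sim0$, and every stratum contains a zero-dimensional one.

The variety $U$ is finite \'etale over $\cR^{GL}$. So the volume form of $\cR^{GL}$ pulls back to a generator of $\cO(K_X+D)$. By Theorem \ref{open} and Proposition \ref{log} (2), its restriction to $\cN$ is a nonzero constant multiple of $\Omega_\cN$. Thus Lemma \ref{corner} applies at each zero-dimensional stratum.

Let $R$ be the henselian local ring at such a point. The groups $H^2(R[1/x_1\cdots x_e],\mu_r)$ and $H^2(\mathbb K,\mu_r)$ are both free $\mathbb Z/r$-modules on the symbols $(x_i,x_j)$ with $i<j$. Hence $\beta$ is trivial on $R[1/x_1\cdots x_e]$.

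Let $D_1$ be a component of $D$. The residue of $\beta$ along $D_1$ is a cyclic \'etale cover of the open stratum of $D_1$. By what we have just shown, it is trivial in an \'etale neighbourhood of every zero-dimensional stratum. Every boundary divisor of $D_1$ contains such a point. So the cover is unramified in codimension one, and by purity it extends to an \'etale cover of $D_1$.

By adjunction, $D_1$ has an anticanonical divisor with simple normal crossings and with a zero-dimensional stratum. Such a variety is rationally connected \cite[\S18 and Proposition 19]{KX}, hence simply connected. So the residue is zero.

All residues vanish, and $\beta$ extends to a class in $\Br(X)$. A point as in the statement gives a morphism to $X$ from a nonsingular projective rational surface. The Brauer group of such a surface is zero.
\end{proof}

For a primitive $p$-th root of unity $\varepsilon$, where $p>1$, let $\mathcal D_p$ be the algebra over $\C(x^p,y^p)$ generated by $x,y$ with $yx=\varepsilon xy$. It is a division algebra of degree $p$. By Proposition \ref{obs}, the conjecture fails as soon as the surface relation has a solution in $M_{r/p}(\mathcal D_p)$, with reduced norms one in the case of $SL_r$.

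\begin{proof}[Proof of Theorem \ref{main}]
The positive part is Theorem \ref{pos}. Let $m>1$ and $d>2$. Take $A_1=x$ and $B_1=y$ in $\mathcal D_m$, with $\varepsilon=\zeta$, and take all other $A_j,B_j$ equal to $1$. This is a point of $\cN\subset\cR^{GL}$ at which $\beta\neq0$. So the conjecture fails by Proposition \ref{obs}.
\end{proof}

The point used in this proof exists for $h=1$ as well.

\begin{proof}[Proof of Theorem \ref{mainSL}]
Part (1) is contained in Theorem \ref{pos}. For (2), choose a prime $p$ dividing $m$. Put $k=r/p\ge2$ and $\boldsymbol\nu=\bmu/p$.

\textbf{Step 1.} Choose general diagonal matrices $\tau_1,\dots,\tau_g\in SL_k(\C)$. Consider the genus zero character variety $\cR'$ with the $2g$ classes of $\tau_j^{\pm1}\otimes1_p$ and the classes $\mathcal C_1,\dots,\mathcal C_n$. These classes are generic. Indeed, a relation that holds for general $\tau_j$ must take mutually inverse eigenvalues from $\tau_j$ and $\tau_j^{-1}$, and it is then a relation for the $\mathcal C_i$.

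The type of $\cR'$ is $p\bde'$, where $\bde'$ consists of $\boldsymbol\nu$ and $2g$ copies of $(1^k)$. Let $d'$ be the number \eqref{dim} for $\bde'$ in genus zero. By Simpson's theorem \cite{Si1}, a genus zero type of rank $k$ that contains $(1^k)$ is nonempty exactly when
\[
d'\ge0\qquad\text{and}\qquad\sum_{i\neq i_0}\big(k-\max_j\delta'^{\,i}_j\big)\ge k\ \text{ for every }i_0 .
\]
The second condition holds here. For $g\ge2$ the sum is at least $3(k-1)$. For $g=1$ it holds because some $\mathcal C_i$ is noncentral, as $d>0$.

For $g\ge2$ we have $d'\ge2(k-1)^2\ge2$. For $g=1$ we have
\[
d'=\sum_i\Big(k^2-\sum_j(\nu^i_j)^2\Big)-2k+2 .
\]
A noncentral class contributes at least $2k-2$ to the sum, with equality only for the partition $(k-1,1)$. So $d'\ge2$, unless $g=1$ and $\boldsymbol\nu$ has a single noncentral entry, equal to $(k-1,1)$.

Suppose $d'\ge2$. Then $\cR'\ne\emptyset$ by \eqref{root}. Theorem \ref{open} and the point used above give a solution of
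\[
A_1A_1'\cdots A_gA_g'\,M_1\cdots M_n=1
\]
in $M_k(\mathcal D_p)$, with $A_j$ conjugate to $\tau_j$ and $A'_j$ conjugate to $\tau_j^{-1}$. Write $A'_j=B_jA_j^{-1}B_j^{-1}$. Every reduced norm of $GL_k(\mathcal D_p)$ is attained on the centralizer $(\mathcal D_p^*)^k$ of $A_j$. So we can give $B_j$ reduced norm one. This is the required solution.

\textbf{Step 2.} In the remaining case $g=1$. We absorb the central classes into the noncentral one. We need $A,B\in GL_k(\mathcal D_p)$ of reduced norm one such that $[A,B]$ is conjugate to $\diag(q,\dots,q,q')$. Here $q\neq q'$, and by genericity $q^p\neq1$ and $q^{k-1}q'$ is a primitive $p$-th root of unity.

Put $(n_j)=(1,-1,0,\dots,0)$. Put $(l_j)=(1,0,-1,0,\dots,0)$ if $k\ge3$, and $(l_j)=(1,-1)$ if $k=2$. The case $k=p=2$ is the exception in the theorem, so $\sigma=\sum n_jl_j$ is prime to $p$. Choose $\varepsilon$ with $\varepsilon^{-\sigma}=q^{k-1}q'$. For general constants $c_j$ with product $1$, put
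\[
a_j=c_jx^{n_j},\qquad a_j'=\varepsilon^{n_jl_j}a_j,\qquad A=\diag(a_j),\qquad Y_0=\diag(y^{l_j}).
\]
Then $A'=Y_0AY_0^{-1}$ is $\diag(a'_j)$.

The Cauchy matrix $Q=\big(1/(a_i-qa_j')\big)$ is defined and invertible over $\C(x)$, and $AQ-qQA'$ has rank one. This remains true if we rescale one column of $Q$ so that $\det Q=1$. Put $B=QY_0$. Then $A$ and $B$ have reduced norm one, and $[A,B]=AQA'^{-1}Q^{-1}$. This is a matrix over $\C(x)$ that differs from the scalar $q$ by a matrix of rank one. Its determinant is $\varepsilon^{-\sigma}=q^{k-1}q'$, so it is conjugate to $\diag(q,\dots,q,q')$.
\end{proof}

\end{document}
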